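\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\O{\mathscr O}
\def\Mean{\mathbb M_\hbar}
\def\cN{\mathcal N}
\def\cM{\mathcal M}
\def\cP{\mathcal P}
\def\fm{\mathfrak m}
\def\sX{\mathsf X}
\def\sY{\mathsf Y}
\def\sR{\mathsf R}
\def\sW{\mathsf W}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

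\title{Quantum ergodicity on the Martinet surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the eigenfunctions of a sub-Laplacian on a closed three-manifold whose distribution ceases to be contact, nondegenerately, on a surface $S$. This is the geometric form of a magnetic field vanishing on a curve. We prove that almost all eigenfunctions equidistribute on $S$ when the foliation of $S$ by singular curves is ergodic, which answers a question of Colin de Verdi\`ere, Hillairet and Tr\'elat. No invariant measure is needed and tangency points are allowed. We then show that equidistribution also takes place across the singular curves. As a result, every closed oriented three-manifold carries an open set of distributions which are quantum ergodic for all metrics. In the other direction, two closed singular curves can split the eigenfunctions into two families of positive density. The main tool is a Rellich identity for the vector fields that preserve the distribution.
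\end{abstract}

\maketitle
\tableofcontents

\section{Motivation and results}

\subsection{About sub-Laplacians with a Martinet surface}
The subject of this article is the high-energy behavior of the eigenfunctions of the sub-Laplacian
\[
\Delta:=-\dv_\mu\nabla
\]
on a closed, connected, oriented manifold $M$ of dimension $3$. Here $\mu$ is a smooth positive density, $D=\ker\alpha$ is the plane field defined by a nowhere vanishing one-form, and $\nabla$ is the gradient along $D$ for a metric $g$ on $D$. All data are smooth. Given a local positive orthonormal frame $(X,Y)$ of $D$, we set
\[
B:=d\alpha(X,Y),\qquad S:=\{B=0\}.
\]
The distribution is contact outside $S$. The following assumption is in force throughout.

\begin{assumption}\label{ass}
The distribution $D$ is bracket generating, $S$ is not empty, and $dB$ does not vanish on $S$.
\end{assumption}

The set $S$ is then the \emph{Martinet surface}. A generic plane field either is contact or satisfies Assumption \ref{ass} (see \cite{Ma1}, \cite{ZZ}). The operator $\Delta$ has discrete spectrum $\lambda_1\le\lambda_2\le\dots$, and we fix an arbitrary orthonormal eigenbasis $(u_j)$ of $L^2(M,\mu)$. The weak limits of subsequences of $|u_j|^2\mu$ are called \emph{quantum limits}.

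The basic example is magnetic. If $\alpha=dz+\mathbf A$ on a circle bundle over a surface, then $B$ is the magnetic field, and $\Delta$ acts on the Fourier mode $e^{iz/h}$ as $h^{-2}(-ih\nabla-\mathbf A)^2$. Montgomery \cite{Mon} began the study of vanishing magnetic fields in order to learn whether the singular curves of sub-Riemannian geometry are visible in the spectrum. His asymptotics were refined by several authors, among them Dombrowski and Raymond \cite{DR}. Recently Benedetto \cite{Ben} reduced the spectrum in energy windows of size $h^{4/3}$, modulo $\O(h^\infty)$, to that of effective Hamiltonians on the zero locus.

We return here to the sub-Riemannian question, with no symmetry assumption, and ask how the singular curves govern the bulk of the eigenfunctions.

\subsection{Concentration on the zero locus}
Choose a vector field $T$ with $\alpha(T)=1$, and let $\Omega$ be the two-form with $\iota_T\Omega=0$ and $\Omega(X,Y)=1$. The \emph{Popp measure} $\cP$ on $M\setminus S$ and its residue $\nu$ on $S$ are defined by
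\[
\cP=|B|^{-1}|\alpha\wedge\Omega|,\qquad \alpha\wedge\Omega=dB\wedge\nu .
\]
We identify the area form $\nu$ with a positive measure. Both measures depend only on $(D,g)$. For a nonempty open set $U\subset S$, we write $\nu_U=\nu(U)^{-1}\nu|_U$.

Colin de Verdi\`ere, Hillairet and Tr\'elat \cite{CHT3} proved that, in the Martinet case, the counting function grows like $\lambda^2\log\lambda$ and the Ces\`aro means of $|u_j|^2\mu$ converge to $\nu_S$. Almost all eigenfunctions therefore concentrate on $S$. The issue is whether they equidistribute individually.

\begin{definition}
The operator $\Delta$ is \emph{quantum ergodic} if every orthonormal eigenbasis has a subsequence of density one along which $|u_j|^2\mu$ converges weakly to $\nu_S$.
\end{definition}

At the energy $\lambda$, the semiclassical parameter is $\hbar=\lambda^{-1/2}$. In the windows considered in \cite{Ben}, $\hbar$ is of order $h^{1/3}$ and the eigenfunctions live at distance $\O(\hbar)$ from $S$. This layer carries a vanishing fraction of the total mass (Lemma \ref{lem:bv}). The logarithm in the Weyl law comes from the distances between $\hbar$ and $1$, and all of these scales have to be treated.

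\subsection{Singular curves}\label{sub:singular}
The \emph{characteristic vector field}
\[
Z:=(XB)Y-(YB)X
\]
is globally defined, horizontal and tangent to $S$. Its zeros on $S$ form the set $\Sigma$ of \emph{tangency points}, where $D=TS$. Its orbits in $S^*:=S\setminus\Sigma$ are the \emph{singular curves}. They depend only on $D$.

\subsubsection{Ergodicity}
We call the singular foliation \emph{ergodic} if every $F\in L^\infty(S,\nu)$ which is invariant under the flow of $Z$ is constant. The flow is not required to preserve a measure equivalent to $\nu$.

For contact structures in dimension $3$, equidistribution of almost all eigenfunctions follows from the ergodicity of the Reeb flow \cite{CHT1}. In \cite{CHT2}, the same authors ask whether the singular curves play this role in the Martinet case, at least when some characteristic vector field preserves $\nu$; see also \cite[Section 7.7.4]{CHT3}. To our knowledge the question has remained open. Savale \cite{Sav} proved a theorem of this type for quasi-contact structures in dimension $4$, which are equiregular of step two, under a volume preservation hypothesis. For the flat Martinet model, propagation along singular curves is studied in \cite{CL}, and Arnaiz \cite{Arn} describes the quantum limits by two-microlocal measures.

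\subsubsection{Cells}
Many singular foliations are dissipative rather than ergodic. A tangency point is \emph{elliptic} if the linearization of $Z|_S$ at this point has non-real eigenvalues.

\begin{definition}
A point of $S^*$ is \emph{transient} if its orbit is not closed and each of its two limit sets is a closed singular curve or an elliptic point. Consider the union of the set of transient points with the interior of the set covered by closed singular curves. This union is open (Lemma \ref{lem:strip}), and its connected components are called the \emph{cells} of $S$.
\end{definition}

\subsection{Strategy}
We use neither a normal form for $\Delta$ nor an Egorov theorem. If the flow of a vector field $V$ preserves $D$, then $[\Delta,V]$ is again a horizontal operator of order two, so that the identity $\langle[\Delta,V]u_j,u_j\rangle=0$ can be used at all scales at once. The trace-free part of this operator is averaged out by the cyclotron motion, as in the first step of the normal form of \cite{CHT1}. What remains is
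\[
\int_M(\dv_\cP V)\,|u_j|^2\,d\mu\longrightarrow0
\]
for almost all $j$. On $S$, the function $\dv_\cP V$ equals $\dv_\nu(V|_S)$. The problem is thus to construct many such fields.

Fields tangent to the singular curves are explicit. Transverse ones are in general only Lipschitz on $S$. We extend them to $M$ by a regularization at the scale $\mathrm{dist}(\cdot,S)^3$, in the spirit of the Beurling--Ahlfors extension \cite{BA}.

\subsection{Main results}

\subsubsection{Equidistribution along the singular curves}
The first theorem answers the question of \cite{CHT2}, without the invariance hypothesis and with no condition on the tangency points.

\begin{theorem}\label{thm:ergodic}
Under Assumption \ref{ass}, if the singular foliation is ergodic, then $\Delta$ is quantum ergodic for every metric $g$ and every density $\mu$.
\end{theorem}

\subsubsection{Equidistribution across the singular curves}
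Ergodicity turns out to be far from necessary.

\begin{theorem}\label{thm:cells}
Under Assumption \ref{ass}, every orthonormal eigenbasis has a subsequence of density one whose quantum limits are supported in $S$ and restrict to a constant multiple of $\nu$ on each cell.

If finitely many cells $U_1,\dots,U_n$ cover $S$ up to a $\nu$-null set, the subsequence can be chosen so that its quantum limits are convex combinations of $\nu_{U_1},\dots,\nu_{U_n}$.
\end{theorem}

On a connected Martinet surface without tangency points, closed singular curves are then the only possible obstruction.

\begin{corollary}\label{cor:torus}
Suppose that $S$ is connected and has no tangency point.
\begin{enumerate}[(i)]
\item If at most one singular curve is closed, or if all of them are, then $\Delta$ is quantum ergodic for every $g$ and $\mu$.
\item If exactly $n$ singular curves are closed, with $2\le n<\infty$, then the second part of Theorem \ref{thm:cells} applies to the $n$ annuli which they bound.
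\end{enumerate}
\end{corollary}

With elliptic points, quantum ergodicity becomes stable under perturbation.

\begin{corollary}\label{cor:sphere}
Suppose that $S$ is a sphere, that its tangency points are elliptic and that no singular curve is closed. Then $\Delta$ is quantum ergodic for every $g$ and $\mu$. On every $M$, there is a nonempty $C^\infty$-open set of distributions with these properties.
\end{corollary}

In this situation the singular flow has no recurrent point in $S^*$, and nothing is assumed about the Reeb flow or the geodesic flow.

\subsubsection{Closed singular curves as barriers}
Our last result shows that ``at most one'' cannot be replaced by ``at most two'' in Corollary \ref{cor:torus}.

\begin{theorem}\label{thm:split}
On every $M$ there are a distribution satisfying Assumption \ref{ass}, a density $\mu$ and a smooth family of metrics $(g_t)_{0\le t\le1}$ with the following properties.
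\begin{enumerate}[(i)]
\item The surface $S$ is a torus without tangency points. Exactly two singular curves are closed, and they bound two annuli $U_+$ and $U_-$.
\item For almost every $t$, every orthonormal eigenbasis is, up to a set of density zero, the union of two subsequences of positive lower density along which $|u_j|^2\mu$ converges to $\nu_{U_+}$ and to $\nu_{U_-}$ respectively.
\end{enumerate}
\end{theorem}

Two questions are left open. The metrics of Theorem \ref{thm:split} have a rotational symmetry on part of $M$, and we do not know whether the splitting occurs for generic metrics. We also do not decide whether the separatrices of a saddle of $Z$ act as barriers.

\subsection{Organization of the article}
Section \ref{sec:conc} turns heat kernel bounds into a duality criterion on $S$. Section \ref{sec:along} contains the Rellich identity and the proof of Theorem \ref{thm:ergodic}. The transverse vector fields are built in Section \ref{sec:across}, where Theorem \ref{thm:cells} and Corollary \ref{cor:torus} are proved. Corollary \ref{cor:sphere} and Theorem \ref{thm:split} are proved in Section \ref{sec:examples}. Appendix \ref{app} states the classical subelliptic estimates that we use.

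\section{Concentration close to the Martinet surface}\label{sec:conc}

\subsection{Geometric preliminaries}
Set $\theta=\iota_Td\alpha$ and $\rho=|\nabla B|=|Z|$. Then
\begin{equation}\label{eq:dalpha}
d\alpha=\alpha\wedge\theta+B\,\Omega .
\end{equation}
Let $\omega$ be the pull-back of $\alpha$ to $S$. Since $\iota_Z\Omega=-dB$ on $D$, we have $\iota_Z(\alpha\wedge\Omega)=\alpha\wedge dB$. Hence, on $S$,
\begin{equation}\label{eq:onS}
\iota_Z\nu=\omega,\qquad d\omega=\omega\wedge\theta,\qquad \dv_\nu Z=-\theta(Z).
\end{equation}
In particular $\dv_\nu Z$ vanishes on $\Sigma$, a fact known from \cite{ZZ} and \cite{BR}. We denote by $\mathcal V(q,\hbar)$ the volume of the sub-Riemannian ball with center $q$ and radius $\hbar$.

\begin{lemma}\label{lem:volume}
We have $\nu(\Sigma)=0$. Moreover, for some $N_0\ge1$, all $q\in M$ and all small $\hbar$,
\begin{equation}\label{eq:volume}
C^{-1}\hbar^4\big(|B|+\hbar\rho+\hbar^{N_0}\big)\le \mathcal V(q,\hbar)\le C\hbar^4\big(|B|+\hbar\big).
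\end{equation}
\end{lemma}

\begin{proof}
For $X$ horizontal and $U$ arbitrary, \eqref{eq:dalpha} gives
\begin{equation}\label{eq:bracket}
\alpha([X,U])=X\alpha(U)+\theta(X)\alpha(U)-B\,\Omega(X,U).
\end{equation}
Thus $\alpha([X,Y])=-B$ and $\alpha([X,[X,Y]])=-XB+\O(|B|)$, and similarly for $[Y,[X,Y]]$. With the bracket condition, \eqref{eq:volume} follows from \eqref{eq:NSW}.

The first assertion is a case of a theorem of Derridj \cite{Der}; here is the argument. If a smooth function $\varphi$ vanishes $\nu$-almost everywhere on $\Sigma$, then $d\varphi$ vanishes on $T_qS=D_q$ at every density point $q$ of $\Sigma$. By induction, all iterated horizontal derivatives of $B$ vanish almost everywhere on $\Sigma$. By \eqref{eq:bracket}, the bracket condition fails at such a point. Hence $\nu(\Sigma)=0$.
\end{proof}

\subsection{Mean density of the eigenfunctions}
Let $N_\hbar$ be the number of eigenvalues $\lambda_j\le\hbar^{-2}$, and write
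\[
\Mean[c_j]=\frac1{N_\hbar}\sum_{\lambda_j\le\hbar^{-2}}c_j .
\]
All limits are taken as $\hbar\to0$. Fix finitely many horizontal fields $X_i$ which span $D$ everywhere. We denote by $\sX^I$ a product of $|I|$ of the operators $\hbar X_i$, and we define the function $|v|_n=\sum_{|I|\le n}|\sX^Iv|$.

\begin{lemma}\label{lem:weyl}
Let $\psi\ge0$ be continuous on $M$ and not identically zero on $S$. For small $\hbar$,
\begin{equation}\label{eq:count}
\sum_{\lambda_j\le\hbar^{-2}}\int\psi|u_j|^2d\mu\asymp N_\hbar\asymp\hbar^{-4}|\log\hbar| .
\end{equation}
Moreover, for every $n$ we have, pointwise on $M$,
\begin{equation}\label{eq:density}
\Mean\big[|u_j|_n^2\big]\le C_n\,e_\hbar,\qquad e_\hbar:=\frac1{|\log\hbar|\,(|B|+\hbar\rho+\hbar^{N_0})}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:heat} and \eqref{eq:volume}, $\Theta(t):=\tr(\psi e^{-t\Delta})\asymp t^{-2}|\log t|$. This gives the upper bound on the sum in \eqref{eq:count}. For the lower bound, choose a large constant $L$ in
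\[
\Theta(t)\le\sum_{\lambda_j\le L/t}\int\psi|u_j|^2d\mu+e^{-L/2}\,\Theta(t/2).
\]
The choice $\psi=1$ gives the order of $N_\hbar$. Finally, by \eqref{eq:heat} and volume doubling,
\[
\sum_je^{-2\hbar^2\lambda_j}|\sX^Iu_j(q)|^2=\int|\sX^I_qp_{\hbar^2}(q,q')|^2d\mu(q')\le\frac{C}{\mathcal V(q,\hbar)},
\]
and \eqref{eq:density} follows.
\end{proof}

We shall need test functions which are not continuous.

\begin{definition}
A bounded Borel function $c$ on $M$ has the \emph{boundary value} $c_0\in L^\infty(S)$ if every point of $S^*$ has a chart $(x,y,z)$, with $S=\{x=0\}$, in which $c(x,\cdot)\to c_0$ in $L^1$ as $x\to0$, $x\neq0$.
\end{definition}

\begin{lemma}\label{lem:bv}
There is $C>0$ such that, if $c$ has the boundary value $c_0$, then
\begin{equation}\label{eq:bv}
\limsup\int|c|\,e_\hbar\,d\mu\le C\|c_0\|_{L^1(\nu)}.
\end{equation}
Furthermore,
\begin{equation}\label{eq:layer}
\int\min(1,\hbar/|B|)\,e_\hbar\,d\mu\longrightarrow0 .
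\end{equation}
\end{lemma}

\begin{proof}
If $\psi\ge0$ is continuous and supported in one of the charts of the definition, integration in $x$ gives
\[
\frac1{|\log\hbar|}\int\frac{\psi|c|}{|B|+\hbar^{N_0}}\,|\alpha\wedge\Omega|\longrightarrow2N_0\int_S\psi|c_0|\,d\nu .
\]
When $c=1$, this holds for every continuous $\psi$. Since $\nu(\Sigma)=0$, we can choose finitely many such functions $\psi_i$, with $\sum\psi_i\le1$, so that $1-\sum\psi_i$ is arbitrarily small in $L^1(\nu)$. As $c$ is bounded, \eqref{eq:bv} follows.

In \eqref{eq:layer}, the region $\{\rho\ge\eps\}$ contributes $\O_\eps(1/|\log\hbar|)$. By \eqref{eq:bv}, the rest contributes at most $C\nu(\{\rho\le2\eps\})+o(1)$. We let $\eps\to0$.
\end{proof}

The next lemma says that almost all eigenfunctions oscillate much faster than $\hbar^{-1}$.

\begin{lemma}\label{lem:HS}
Let $Q_\hbar$ be a linear map from the span of $\{u_j:\lambda_j\le\hbar^{-2}\}$ to the usual Sobolev space $H^1(M)$, with $\|Q_\hbar u\|_{H^1}\le C\hbar^{-4/3}\|u\|$. Then $\Mean[\|Q_\hbar u_j\|^2]\to0$.
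\end{lemma}

\begin{proof}
The $n$-th singular value of the inclusion $H^1(M)\subset L^2(M)$ is $\O(n^{-1/3})$. Hence $\sum\|Q_\hbar u_j\|^2\le C\hbar^{-8/3}N_\hbar^{1/3}$, which is $o(N_\hbar)$ by \eqref{eq:count}.
\end{proof}

\begin{remark}
By ellipticity, Lemma \ref{lem:HS} applies to any pseudodifferential operator of order zero microsupported away from the line bundle $D^\perp$. The microlocal lifts of almost all eigenfunctions thus concentrate on $D^\perp$. For real eigenfunctions their limits are even, so they are determined by their projections to $M$. For real bases, our results therefore describe the limits in phase space as well.
\end{remark}

\subsection{A duality criterion}\label{sub:duality}
For a bounded real Borel function $c$, set
\[
\Var(c)=\limsup\Mean\Big[\Big|\int c\,|u_j|^2d\mu\Big|\Big].
\]
This is a seminorm. If $c$ has the boundary value $c_0$, then $\Var(c)\le C\|c_0\|_{L^1(\nu)}$ by \eqref{eq:density} and \eqref{eq:bv}. On continuous functions, $\Var$ therefore depends only on the restriction to $S$, and it extends to a continuous seminorm on $L^1(S,\nu)$. Subtracting continuous functions from $c$, we see that $\Var(c)=\Var(c_0)$. Let
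\[
\cN=\{c_0\in L^1(S,\nu):\Var(c_0)=0\},
\]
and let $\cN^\perp\subset L^\infty(S,\nu)$ be its annihilator. The subspace $\cN$ is closed, so the Hahn--Banach theorem gives
\begin{equation}\label{eq:dual}
c_0\in\cN\iff\int_SFc_0\,d\nu=0\quad\text{for all }F\in\cN^\perp .
\end{equation}
Given countably many functions with $\Var(c)=0$, the usual diagonal extraction (see \cite{CHT1}) yields one subsequence of density one along which $\int c|u_j|^2d\mu\to0$ for all of them. Our task is thus to find constraints on the elements of $\cN^\perp$.

\section{Equidistribution along the singular curves}\label{sec:along}

\subsection{Isotropy of the horizontal gradient}
On the domain $\mathcal U$ of a frame $(X,Y)$, put $\sX=\hbar X$, $\sY=\hbar Y$ and $\sW=\sX+i\sY$. Then
\[
\sW u\,\sW\bar u=|\sX u|^2-|\sY u|^2+2i\,\mathrm{Re}(\sX u\,\overline{\sY u}).
\]

\begin{proposition}\label{prop:iso}
If $c$ has a boundary value, then
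\begin{equation}\label{eq:equi}
\Mean\Big[\Big|\int c\,\big(|\hbar\nabla u_j|^2-\hbar^2\lambda_j|u_j|^2\big)d\mu\Big|\Big]\longrightarrow0 .
\end{equation}
If in addition $c$ has compact support in $\mathcal U$, then
\begin{equation}\label{eq:iso}
\Mean\Big[\Big|\int c\,\sW u_j\,\sW\bar u_j\,d\mu\Big|\Big]\longrightarrow0 .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:density} and \eqref{eq:bv}, we may assume that $c$ is smooth. The integral in \eqref{eq:equi} is then $-\frac{\hbar^2}2\int(\Delta c)|u_j|^2d\mu$, which proves \eqref{eq:equi}. The integral in \eqref{eq:iso} is $-\langle c\sW^2u_j,u_j\rangle+\O(\hbar)$.

Choose $\psi\in C_c^\infty(\mathcal U,[0,1])$ equal to $1$ near $\supp c$, and a vector field $R$ on $M$ equal to $[X,Y]$ near $\supp\psi$. We use the self-adjoint operator
\[
\Lambda=-i\hbar^2\big(R+\tfrac12\dv_\mu R\big)
\]
and the positive measures $\fm_\hbar$ on $\R$, of mass at most one, given by
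\[
\int f\,d\fm_\hbar=\Mean\big[\langle f(\Lambda)\psi u_j,\psi u_j\rangle\big].
\]

\smallskip
\emph{Step 1: negligible operators.} Let $\sR=[\sX,\sY]$. Consider the algebra generated by $C^\infty(\mathcal U)$, $\hbar$, $\sX$ and $\sY$, and its two-sided ideal $\mathcal J$ generated by $\hbar$, $[\sX,\sR]$ and $[\sY,\sR]$. We claim that for $Q\in\mathcal J$ there is $n$ such that, on $\supp\psi$,
\begin{equation}\label{eq:ideal}
|Qv|\le C\min(1,\hbar/|B|)\,|v|_n .
\end{equation}
Indeed, $BT+[X,Y]$ is horizontal, so the product of any vector field by $B$ is a smooth combination of $X$, $Y$ and $[X,Y]$. Each generator of $\mathcal J$ is therefore $\hbar/B$ times an element of the algebra. On $\{|B|\ge\hbar\}$ we have $\sX^I(\hbar/B)=\O(\hbar/|B|)$, which gives \eqref{eq:ideal} there. Elsewhere the bound is trivial.

By \eqref{eq:density} and \eqref{eq:layer}, $\Mean[\|Qu_j\|^2]\to0$ for every $Q\in\mathcal J$ with coefficients supported in $\supp\psi$. Modulo $\mathcal J$, and near $\supp\psi$, smooth functions and $\Lambda\equiv-i\sR$ are central, and
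\[
\hbar^2\Delta\equiv-\sX^2-\sY^2,\qquad[\hbar^2\Delta,\sW]\equiv2\Lambda\sW .
\]
For $n\ge1$ this gives $[\hbar^2\Delta,c\sW^2\Lambda^{n-1}]\equiv4c\sW^2\Lambda^n$. A commutator with $\Delta$ has zero expectation in an eigenfunction, so $\Mean[|\langle c\sW^2\Lambda^nu_j,u_j\rangle|]\to0$.

We can thus replace $c\sW^2$ by $c\sW^2P(\Lambda)$, for any real polynomial $P$ with $P(0)=1$. Since $\|(c\sW^2)^*u_j\|\le C$ by \eqref{eq:RS}, we obtain
\begin{equation}\label{eq:poly}
\limsup\Mean\big[|\langle c\sW^2u_j,u_j\rangle|\big]\le C\limsup\Big(\int P^2\,d\fm_\hbar\Big)^{1/2},
\end{equation}
with $C$ independent of $P$.

\smallskip
\emph{Step 2: the limits of $\fm_\hbar$ have compact support.} By \eqref{eq:RS},
\[
\|\Lambda v\|\le\tfrac12C_0\big(\|\hbar^2\Delta v\|+\|v\|\big)
\]
for some $C_0$. Apply this to $v=\Lambda^n\psi u_j$, noting that $[\hbar^2\Delta,\Lambda^n\psi]\in\mathcal J$. By induction, $\limsup\int\zeta^{2n}d\fm_\hbar(\zeta)\le C_0^{2n}$ for all $n$. Every weak limit of $\fm_\hbar$ is therefore supported in $[-C_0,C_0]$, and the moments converge along the corresponding sequence.

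\smallskip
\emph{Step 3: there is no mass at the origin.} Fix $s\neq0$. For $q\in\supp\psi$, put $q_s=e^{s\hbar^2R}q$. We claim that there is $L=L(s)$ such that, for small $\hbar$, the sub-Riemannian distance satisfies
\begin{equation}\label{eq:dist}
|B(q)|\ge L\hbar\ \Longrightarrow\ d(q,q_s)^2\ge c_1|s|\hbar^2,
\end{equation}
with $c_1>0$ independent of $s$.

Suppose that a horizontal path of length $l\le\hbar\sqrt{|s|}$ joins $q$ to $q_s$. Close it up with the orbit of $R$. In a chart, the cone over this loop has area $\O((l+|s|\hbar^2)^2)$, and it has diameter at most $|B(q)|$ if $L$ is large. Let $\varphi$ be the affine function with $\varphi(q)=0$ and $d\varphi(q)=\theta(q)$. By \eqref{eq:dalpha}, $|d(e^\varphi\alpha)|\le C|B(q)|$ on the cone. Since $\alpha(R)=-B$, Stokes' formula gives
\[
\tfrac12|s|\hbar^2|B(q)|\le\Big|\oint e^\varphi\alpha\Big|\le C(l+|s|\hbar^2)^2|B(q)|,
\]
and \eqref{eq:dist} follows.

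Define $\tilde\fm_\hbar$ in the same way as $\fm_\hbar$, but summing over all $j$ with the weights $N_\hbar^{-1}e^{1-\hbar^2\lambda_j}$. Then $\fm_\hbar\le\tilde\fm_\hbar$, and $\tilde\fm_\hbar$ has bounded mass. The operator $e^{is\Lambda}$ is the pull-back by $q\mapsto q_s$, multiplied by a factor which tends to $1$. Hence, for small $\hbar$,
\[
\Big|\int e^{is\zeta}d\tilde\fm_\hbar(\zeta)\Big|\le\frac C{N_\hbar}\int_{\supp\psi}p_{\hbar^2}(q,q_s)\,d\mu(q)\le Ce^{-c_2|s|}+o(1).
\]
Here we used \eqref{eq:heat}, together with \eqref{eq:dist} on $\{|B|\ge L\hbar\}$ and \eqref{eq:layer} on its complement. We now express $e^{-\zeta^2/2\delta^2}$ through its Fourier transform and use dominated convergence. This gives $\limsup\fm_\hbar([-\delta,\delta])\le C\delta$.

\smallskip
Finally, take $P(\zeta)=(1-\zeta^2/C_0^2)^n$. Steps 2 and 3 give
\[
\limsup\int P^2d\fm_\hbar\le C\delta+(1-\delta^2/C_0^2)^{2n}.
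\]
We let $n\to\infty$ and then $\delta\to0$ in \eqref{eq:poly}.
\end{proof}

\subsection{The Rellich identity}
Write $(X_1,X_2)=(X,Y)$. A vector field $V$ \emph{preserves} $D$ if $[X_i,V]=\sum_k\gamma_{ik}X_k$ for some functions $\gamma_{ik}$. The matrix $K=\gamma+\gamma^t$ then represents the tensor $L_Vg$ on $D$. Outside $S$, the frame $(X,Y,[X,Y])$ has unit Popp volume, and $[[X,Y],V]=(\tr\gamma)[X,Y]$ modulo $D$ by the Jacobi identity. Therefore
\begin{equation}\label{eq:divP}
\dv_\cP V=2\tr\gamma=\tr K .
\end{equation}

\begin{proposition}\label{prop:rellich}
Let $V$ be a continuous vector field on $M$ which is smooth and preserves $D$ on $M\setminus S$. Suppose that $\dv_\mu V$ and the coefficients of $K$ are bounded and have boundary values. Then the boundary value of $\dv_\cP V$ belongs to $\cN$.
\end{proposition}

\begin{proof}
If $\Delta u=\lambda u$, the vector field
\[
\mathcal F=2\,\mathrm{Re}\big(\overline{Vu}\,\nabla u\big)-\big(|\nabla u|^2-\lambda|u|^2\big)V
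\]
satisfies, on $M\setminus S$,
\[
\dv_\mu\mathcal F=\sum_{i,k}K_{ik}X_iu\,\overline{X_ku}-(\dv_\mu V)\big(|\nabla u|^2-\lambda|u|^2\big).
\]
Integrate over $\{|B|>\eps\}$. Since $\mathcal F$ is continuous, the two boundary terms cancel as $\eps\to0$. The right-hand side thus has zero integral on $M$.

We take $u=u_j$ and multiply by $\hbar^2$. The last term tends to zero in mean by \eqref{eq:equi}. So does the contribution of the trace-free part of $K$, by \eqref{eq:iso} and a partition of unity. Using \eqref{eq:divP} and \eqref{eq:equi} for the remaining term, we get
\[
\Mean\Big[\hbar^2\lambda_j\Big|\int(\dv_\cP V)|u_j|^2d\mu\Big|\Big]\longrightarrow0 .
\]
By \eqref{eq:count}, the proportion of indices with $\hbar^2\lambda_j\le\eps$ is asymptotically $\O(\eps^2)$. Hence $\Var(\dv_\cP V)=0$.
\end{proof}

\subsection{Vector fields tangent to the singular curves}
For a one-form $\xi$, set $J\xi=\xi(X)Y-\xi(Y)X$. Then $\iota_{J\xi}\Omega=-\xi$ on $D$, and $Z=J\,dB$. If $f$ is smooth on $M\setminus S$, Cartan's formula and \eqref{eq:dalpha} show that
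\begin{equation}\label{eq:Vf}
V_f=fT+B^{-1}J(df+f\theta)
\end{equation}
is the unique vector field on $M\setminus S$ which preserves $D$ and satisfies $\alpha(V_f)=f$.

\begin{proposition}\label{prop:along}
Every $F\in\cN^\perp$ is invariant under the flow of $Z$.
\end{proposition}

\begin{proof}
Let $\varphi\in C^\infty(M)$ and $f=\frac12B^2\varphi$. The field
\[
V_f=\varphi Z+\tfrac12B\,J(d\varphi+\varphi\theta)+\tfrac12B^2\varphi\,T
\]
is smooth on $M$, preserves $D$, and equals $\varphi Z$ on $S$. In coordinates with $x=B$, write $\cP=\varpi|x|^{-1}dx\,dy\,dz$, so that $\nu=\varpi\,dy\,dz$. The component $v\,\partial_x$ of $V_f$ has Popp divergence $x\partial_x(v/x)+v\,\partial_x\log\varpi$, which vanishes on $S$. Hence $\dv_\cP V_f=\dv_\nu(\varphi Z)$ on $S$.

By Proposition \ref{prop:rellich}, $\int F\,L_Z(\varphi\nu)=0$ for all $\varphi$. It follows that $\int F\,(e^{\tau Z})^*(\varphi\nu)$ is independent of $\tau$, which is the claim.
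\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ergodic}]
By Proposition \ref{prop:along} and ergodicity, $\cN^\perp$ consists of constants. By \eqref{eq:dual}, $\Var(\varphi-\int\varphi\,d\nu_S)=0$ for every real $\varphi\in C(M)$. We extract a subsequence of density one for a countable dense family of such functions.
\end{proof}

\section{Equidistribution across the singular curves}\label{sec:across}

\subsection{Rescaled tubular coordinates}
Set $G=\nabla B$ and, on $\{\rho>0\}$,
\[
E=T-\rho^{-2}(TB)\,G .
\]
Then $EB=0$, $\alpha(E)=1$ and $|E|\le C/\rho$ in any Riemannian metric. The three fields $G$, $Z$ and $\rho^4E$ are smooth on $M$. They vanish on $\{\rho=0\}$ and form a frame elsewhere. Since $GB=\rho^2$, the map $(x,q)\mapsto e^{xG}q$ is a diffeomorphism from $\R\times S^*$ onto an open subset of $M$. For $q\in S^*$, let
\[
\Phi_q(x,y,z)=e^{xG}\,e^{yZ}\,e^{z\rho^4E}q .
\]
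We call a family of objects \emph{uniform} if it is bounded in $C^\infty$ independently of $q\in S^*$. In the absence of tangency points, the next lemma follows from compactness.

\begin{lemma}\label{lem:charts}
There is $\eps>0$ such that each $\Phi_q$ is a local diffeomorphism on $(-\eps,\eps)^3$, and the pull-backs of the following objects are uniform: the frame $(G,Z,\rho^4E)$, its dual coframe, any fixed smooth function on $M$, $\log(\rho/\rho(q))$ and $\log(B/x\rho^2)$.
\end{lemma}

\begin{proof}
Put $\beta=B/\rho^2$. In a local frame, let $\mathcal B$ be the algebra generated by the smooth functions together with $\rho$, $XB/\rho$, $YB/\rho$ and $\beta$. Its elements are bounded on $\{|\beta|\le1\}$. For every smooth field $U$, the functions $U\rho$, $\rho\,U(XB/\rho)$ and $\rho\,U(YB/\rho)$ lie in $\mathcal B$. Moreover,
\[
\rho X\beta=XB/\rho-2\beta X\rho,\qquad\rho^4T\beta=\rho^2TB-2\beta\rho^3T\rho ,
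\]
and similarly for $\rho Y\beta$. Thus $\mathcal B$ is stable under $\rho X$, $\rho Y$ and $\rho^4T$, and it contains the derivatives of $\log\rho$ along these fields. Since $\rho^2[X,Y]+\beta\rho^4T$ is $\rho^2$ times a smooth horizontal field, the $\mathcal B$-module spanned by the three fields is a Lie algebra. The frame $(G,Z,\rho^4E)$ is another basis of this module. Its structure functions, and all their derivatives along the frame, are therefore bounded on $\{|\beta|\le1\}$.

We have $G\beta=1-2\beta\,G\log\rho$, so $\beta/x$ is close to $1$ for small $\eps$. In particular, the image of $\Phi_q$ lies in $\{|\beta|\le1\}$.

In the coordinates, $\partial_x=G$ everywhere, $\partial_y=Z$ on $\{x=0\}$, and $\partial_z=\rho^4E$ on $\{x=y=0\}$. The relations $[\partial_y,\partial_z]=0$ on $\{x=0\}$ and $[\partial_x,\partial_y]=[\partial_x,\partial_z]=0$ are linear differential equations for the components of $\partial_y$ and $\partial_z$ in the frame. Their coefficients are the structure functions. By Gronwall's lemma, the matrix of components is close to the identity. A coordinate derivative of order $n$ of an element of $\mathcal B$ involves only derivatives of order less than $n$ of this matrix. All the bounds follow by induction on $n$.
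\end{proof}

The maps $\Phi_q$ serve only to pull back estimates, so their injectivity is not needed. In these coordinates,
\[
\alpha=m\,(dz+r\,dy),\qquad D=\mathrm{span}(X_0,Y_0),\qquad X_0=\partial_x,\quad Y_0=\partial_y-r\partial_z,
\]
where $r$ and $\log(m/\rho(q)^4)$ are uniform. We have $r=0$ on $S$, and $m\,\partial_xr=B\,\Omega(X_0,Y_0)$. Consequently,
\begin{equation}\label{eq:r}
r/x^2\quad\text{and}\quad x/\partial_xr\quad\text{are uniform}.
\end{equation}
Computing $L_G\alpha$ and $L_Z\omega$ with \eqref{eq:dalpha}, we also find
\begin{equation}\label{eq:m}
\partial_xm=-\theta(G)m,\qquad\partial_ym=-\theta(Z)m\qquad\text{on }\{x=0\}.
\end{equation}

\subsection{Extension of transverse vector fields}

\begin{proposition}\label{prop:extension}
Let $a$ be a real locally Lipschitz function on $S^*$ such that
\begin{equation}\label{eq:admissible}
Za+\theta(Z)a=0,\qquad|a|\le C\rho^4,\qquad|Ea|\le C .
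\end{equation}
Then $\dv_\nu(aE)\in\cN$.
\end{proposition}

\begin{proof}
Let $k_0\in C_c^\infty(-1,1)$ have integral $1$. Let $\chi$ be a cutoff function equal to $1$ near $0$, with sufficiently small support. For $q\in S^*$, define
\begin{equation}\label{eq:f}
f(e^{xG}q)=\chi(x)\,e^{-\int_0^x\theta(G)(e^{x'G}q)\,dx'}\int a\big(e^{x^3s\,\rho^4E}q\big)\,k_0(s)\,ds ,
\end{equation}
and put $f=0$ elsewhere. The closure of the tube $\{e^{xG}q:x\in\supp\chi,\ q\in S^*\}$ adds to it only points of $\Sigma$. We check the hypotheses of Proposition \ref{prop:rellich} for $V=V_f$. We work in the charts $\Phi_q$, restricted to a smaller cube.

\smallskip
\emph{Step 1: a class of functions.} By \eqref{eq:m} and \eqref{eq:admissible}, we have $a=m\,b(z)$ on $S$, where $b$ and $b'$ are bounded independently of $q$. For a bounded function $c$, and a uniform kernel $k$ supported in a fixed bounded interval of $s$, write
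\[
\mathcal I(c,k)=\int c(z+x^3s)\,k(s,x,y,z)\,ds .
\]
This function is bounded, and smooth for $x\neq0$. Its boundary value is $c(z)\int k(s,0,y,z)\,ds$. Integration by parts gives
\begin{align*}
x\partial_x\mathcal I(c,k)&=\mathcal I\big(c,\,x\partial_xk-3\partial_s(sk)\big),\\
x^3\partial_z\mathcal I(c,k)&=\mathcal I\big(c,\,x^3\partial_zk-\partial_sk\big).
\end{align*}
Let $\cM$ be the set of the sums $\mathcal I(b,k)+\mathcal I(b',\tilde k)$. It is stable under multiplication by uniform functions. By the two formulas above and \eqref{eq:r}, it has the following property:
\begin{equation}\label{eq:zero}
\begin{gathered}
x\partial_x,\ x^3\partial_z\text{ and }xY_0\text{ map }\cM\text{ to elements of }\cM\\
\text{with zero boundary value.}
\end{gathered}
\end{equation}

\smallskip
\emph{Step 2: the function $H=f/m$.} The flow of $\rho^4E$ on $S$ changes the coordinate $z$, in time $t$, by $t\,c(t,y,z)$, where $c$ is uniform and close to $1$. After the change of variable $s\mapsto s\,c(x^3s,y,z)$ in \eqref{eq:f}, we get $H=\mathcal I(b,k)$ for a uniform kernel $k$ with
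\[
\int k\,ds=\chi(x)\,e^{-\int_0^x\theta(G)}\,\frac{m(0,y,z)}{m(x,y,z)}+\O(x^3).
\]
By \eqref{eq:m}, this equals $1+x^2\kappa$ with $\kappa$ uniform. Hence $k-(1+x^2\kappa)k_0$ is the $s$-derivative of a compactly supported uniform kernel. One more integration by parts gives
\begin{equation}\label{eq:H}
H=(1+x^2\kappa)H_0+x^3H_1,\qquad H_0=\mathcal I(b,k_0),\quad H_1\in\cM .
\end{equation}
Note that $\partial_zH_0=\mathcal I(b',k_0)$. Thus $X_0H_0=3x^2\mathcal I(b',sk_0)$ and $Y_0H_0=-r\,\partial_zH_0$ both lie in $x^2\cM$.

\smallskip
\emph{Step 3: the vector field.} In the coordinates, $V=H\partial_z+v_1X_0+v_2Y_0$, where
\[
v_1=-\frac{Y_0H+H\partial_zr}{\partial_xr},\qquad v_2=\frac{X_0H}{\partial_xr}.
\]
By \eqref{eq:r}, \eqref{eq:zero} and \eqref{eq:H},
\[
v_1\in x\cM,\qquad v_2\in\kappa_1H_0+x\cM,
\]
with $\kappa_1$ uniform. So $V$ extends continuously to $S^*$, where it equals $b\,\partial_z+\kappa_1b\,\partial_y$. Its components are bounded independently of $q$. Hence $|V|\le C\rho$, and $V$ extends continuously by zero to $\Sigma$.

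By \eqref{eq:zero}, the functions $X_0v_i$, $Y_0v_i$ and $\partial_zH$ lie in $\cM$. Applying the horizontal fields $[X_0,V]$ and $[Y_0,V]$ to the functions $x$ and $y$, we get
\[
[X_0,V]=(X_0v_1)X_0+(X_0v_2)Y_0,\qquad[Y_0,V]=(Y_0v_1)X_0+(Y_0v_2)Y_0 .
\]
Up to constant powers of $\rho(q)$, the matrix of $g$ in the frame $(X_0,Y_0)$ and the density of $\mu$ are uniform, and so are their inverses. Therefore $\dv_\mu V$ and the coefficients of $K$ in an orthonormal frame lie in $\cM$. They are bounded on $M\setminus S$ and have boundary values.

\smallskip
\emph{Step 4: the boundary value.} Writing $\cP=\varpi|x|^{-1}dx\,dy\,dz$, we have
\[
\dv_\cP V=x\partial_x(v_1/x)+Y_0v_2-v_2\,\partial_zr+\partial_zH+V\log\varpi .
\]
By \eqref{eq:zero}, the boundary value of this function is
\[
b\,\partial_y\kappa_1+b'+V\log\varpi=\dv_\nu(V|_S).
\]
It remains to identify $V|_S$. With $\xi=df+f\theta$, formula \eqref{eq:Vf} reads
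\[
V=fT+(B\rho^2)^{-1}\big(\xi(G)Z-\xi(Z)G\big).
\]
Since $a$ is locally Lipschitz, \eqref{eq:f} gives $\xi(G)=\O(x^2)$. On $S^*$, the field $V$ is thus a combination of $T$ and $G$. It is tangent to $S$ and satisfies $\alpha(V)=a$, so $V=aE$. Proposition \ref{prop:rellich} concludes the proof.
\end{proof}

\subsection{Strips of singular curves}
We now produce functions satisfying \eqref{eq:admissible}. For transient points we rely on the distortion estimate of Denjoy and Schwartz (see \cite[Chapters 12 and 14]{KH}).

\begin{lemma}\label{lem:strip}
Let $q$ be a transient point, or an interior point of the set covered by closed singular curves. Then $q$ has an invariant open neighborhood $\mathcal S\subset S^*$, made of points of the same kind, with a submersion $\sigma:\mathcal S\to(-1,1)$ whose fibers are singular curves and such that $\omega=w\,d\sigma$, where
\[
0<w\le C\rho^4,\qquad|Ew|\le C,\qquad C^{-1}\le\ell(\sigma):=\int w\,d\tau\le C .
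\]
The integral is taken over the fiber, and $\tau$ is the time of the flow of $Z$. The closure of $\mathcal S$ meets $\Sigma$ in at most two points, which are elliptic.
\end{lemma}

\begin{proof}
Since $S$ is oriented, the return map near a closed singular curve is increasing. A nearby point which is not fixed converges to a fixed point in one time direction, so its orbit is not closed. In the second case of the lemma, the return map is therefore the identity. We then take for $\mathcal S$ a thin annulus of closed curves, and the bounds hold by compactness.

Let $q$ be transient, and consider its forward limit set. If this is a closed curve, take a one-sided transversal with coordinate $t\ge0$. If it is an elliptic point, the eigenvalues are imaginary by \eqref{eq:onS}. We then take polar coordinates $(t,\vartheta)$ in which the linear part of $Z$ is a rotation, and we use a ray as the transversal.

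In both cases the return map $\Pi$ is smooth up to $t=0$, $\Pi'>0$, and the return time is bounded. In the elliptic case $\rho\asymp t$ and $dt/d\vartheta=t^2c(\vartheta)+\O(t^3)$, where $c$ is a cubic form in $(\cos\vartheta,\sin\vartheta)$. As $c$ has zero mean,
\begin{equation}\label{eq:cubic}
\Pi(t)=t+\O(t^3).
\end{equation}

The orbit of $q$ spirals towards $t=0$, so $\Pi(t)<t$ on some interval $(0,t_0]$. The flow carries a sufficiently short transversal through $q$, parametrized by $\sigma\in[-1,1]$, to an interval $J_0\subset(0,t_0)$ which is disjoint from $\Pi(J_0)$. The intervals $J_n=\Pi^n(J_0)$ are then pairwise disjoint. The same construction applies in negative time. All points of the transversal are thus transient, and each orbit meets it at most once. Its interior sweeps out an open set $\mathcal S$ with coordinates $(\tau,\sigma)\in\R\times(-1,1)$. We orient $\sigma$ so that $w>0$. By \eqref{eq:onS},
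\begin{equation}\label{eq:w}
\nu=w\,d\tau\wedge d\sigma,\qquad Zw+\theta(Z)w=0 .
\end{equation}

The oscillation of $\log(\Pi^n)'$ on $J_0$ is at most $C\sum_k|J_k|\le Ct_0$, so $(\Pi^n)'\le C|J_n|$ on $J_0$. Since $|\omega|\le C\rho$, we obtain $w\le C\rho|J_n|$ on $J_n$. This bound persists until the next return, because $Z\log w$ and $Z\log\rho$ are bounded. Moreover $|J_n|\le C\rho^3$: this is trivial near a closed curve, and follows from \eqref{eq:cubic} near an elliptic point. We conclude that $w\le C\rho^4$ and, summing over $n$, that $\ell\le C$. The lower bound on $\ell$ comes from $|\tau|\le1$.

Finally, $d\omega=\omega\wedge\theta$ means that $d\log w+\theta=\eta\,d\sigma$ on $\mathcal S$ for some function $\eta$. Differentiating gives $d\theta=\partial_\tau\eta\,d\tau\wedge d\sigma$, so $|\partial_\tau\eta|\le Cw$ by \eqref{eq:w}. Thus $|\eta|\le C(1+\ell)$ is bounded. As $E\sigma=1/w$, the function $Ew=\eta-w\,\theta(E)$ is bounded too.
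\end{proof}

\begin{proposition}\label{prop:across}
Every $F\in\cN^\perp$ is constant almost everywhere on each cell.
\end{proposition}

\begin{proof}
It is enough to work on a set $\mathcal S$ given by Lemma \ref{lem:strip}. There, $F$ is a function of $\sigma$ by Proposition \ref{prop:along}.

Let $\phi\in C_c^\infty(-1,1)$, and put $a=\phi(\sigma)w$ on $\mathcal S$ and $a=0$ elsewhere. On $\mathcal S$ we have $Ea=\phi'+\phi\,Ew$, and \eqref{eq:admissible} holds. In a small flow box of $S^*$, the function $a$ is a sum of smooth functions with disjoint supports and uniformly bounded gradients, one for each passage of the strip. Hence $a$ is locally Lipschitz on $S^*$, and its differential vanishes almost everywhere outside $\mathcal S$.

The function $\dv_\nu(wE)=Ew+w\dv_\nu E$ is bounded, because $\rho^4\dv_\nu E=\dv_\nu(\rho^4E)-E(\rho^4)$ is bounded. So $\ell_1(\sigma):=\int\dv_\nu(wE)\,w\,d\tau$ is bounded, and Proposition \ref{prop:extension} gives
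\begin{equation}\label{eq:transverse}
0=\int_SF\,\dv_\nu(aE)\,d\nu=\int_{-1}^1F\,(\phi'\ell+\phi\,\ell_1)\,d\sigma .
\end{equation}
This identity also holds with $F$ replaced by $1$, by the divergence theorem. Indeed, $aE$ is bounded, and it is locally Lipschitz outside at most two points. Therefore $\ell'=\ell_1$, and $\ell$ is Lipschitz.

Now \eqref{eq:transverse} reads $\int F(\phi\ell)'d\sigma=0$. By approximation, it extends to all compactly supported Lipschitz functions $\phi$. Since $\ell\ge C^{-1}$, we conclude that $F$ is constant.
\end{proof}

\subsection{Description of the quantum limits}

\begin{proof}[Proof of Theorem \ref{thm:cells}]
By Proposition \ref{prop:across} and \eqref{eq:dual}, $\cN$ contains every integrable function of zero mean which vanishes outside some cell.

For a cell $U$, let $c_U$ be the pull-back of $\mathbf 1_U$ to a fixed tubular neighborhood of $S$, extended by zero. If $\varphi\in C(M)$ vanishes on $S\setminus U$, then $\varphi-(\int\varphi\,d\nu_U)c_U$ is annihilated by $\Var$. So is $B^2$. There are at most countably many cells, and the extraction of Section \ref{sub:duality} gives the first assertion.

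If $U_1,\dots,U_n$ cover $S$ up to a null set, then $\varphi-\sum_i(\int\varphi\,d\nu_{U_i})c_{U_i}$ is annihilated by $\Var$ for every $\varphi\in C(M)$. Along a subsequence of density one we thus have
\[
|u_j|^2\mu-\sum_i\Big(\int c_{U_i}|u_j|^2d\mu\Big)\nu_{U_i}\rightharpoonup0 .
\]
The coefficients are nonnegative, and their sum tends to $1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:torus}]
The surface $S$ is oriented and carries a nowhere vanishing vector field, so it is a torus.

Suppose that no orbit is closed. Then the flow has a global transversal circle, and the return map is a smooth diffeomorphism with irrational rotation number \cite[Section 14.2]{KH}. By the theorem of Katok and Herman, such a map is ergodic for the Lebesgue measure class \cite[Section 12.7]{KH}. Theorem \ref{thm:ergodic} applies.

Suppose now that some orbit is closed. Closed orbits are not contractible, since $Z$ has no zero. We cut $S$ along one of them and apply the Poincar\'e--Bendixson theorem in the resulting annulus. It shows that every orbit which is not closed is transient. If there are exactly $n$ closed orbits, with $1\le n<\infty$, the cells are therefore the $n$ complementary annuli. If all orbits are closed, $S$ is a single cell. Theorem \ref{thm:cells} gives the remaining assertions.
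\end{proof}

\section{Stable examples and barriers}\label{sec:examples}

\subsection{A local model}
By Martinet's theorem \cite{Ma2}, $M$ carries a contact form. On $\R^3$ we use the coordinates $r=(x_1^2+x_2^2)/2$, $\vartheta=\arg(x_1+ix_2)$ and $z$. By Darboux's theorem and a dilation, a constant multiple of the contact form equals $dz+r\,d\vartheta$ in a chart containing an arbitrarily large ball. In this chart we replace it by
\begin{equation}\label{eq:model}
\alpha=dz+A(r,z)\,d\vartheta ,
\end{equation}
where $A$ is smooth on $\{r\ge0\}$, $A(0,z)=0$, and $A=r$ outside a compact set. The function $B$ is then a nonvanishing multiple of $\partial_rA$. Away from the axis, $D$ is spanned by
\[
X_1=\partial_r,\qquad X_2=\partial_\vartheta-A\,\partial_z .
\]

In the two examples below, we prescribe $A$ near a compact set on which $\partial_rA\le0$, and we extend it so that $\partial_rA>0$ outside this set. Locally in $z$, this amounts to extending an increasing function of $r$. The conditions are convex, so the local extensions can be glued by a partition of unity in $z$.

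\subsection{Martinet spheres}

\begin{proof}[Proof of Corollary \ref{cor:sphere}]
Since no singular curve is closed, the return map around an elliptic point has no nonzero fixed point. Each tangency point therefore attracts a neighborhood in one time direction. By the Poincar\'e--Bendixson theorem, every limit set contains a tangency point, and so reduces to it. All points of $S^*$ are transient, and $S^*$ is a single cell of full measure. Theorem \ref{thm:cells} gives quantum ergodicity.

For the existence statement, take $A=\frac12r^2+r(z^2-1)$ near $\{r+z^2\le1\}$. Then $S$ is the ellipsoid $\{r+z^2=1\}$. Its tangency points are the two poles. There, the linear part of $Z$ is a nonzero multiple of $\partial_\vartheta$. In particular, a second horizontal derivative of $B$ is nonzero at the poles, and Assumption \ref{ass} holds by \eqref{eq:bracket}. Along singular curves,
\[
\frac{dz}{d\vartheta}=\frac{r^2}2,\qquad\frac{dr}{d\vartheta}=-zr^2 .
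\]
So $Zz\neq0$ on $S^*$. At each pole, the return map in the variable $t=\sqrt{2r}$ is $t+ct^3+\O(t^4)$ with $c\neq0$.

Now perturb $\alpha$ slightly. Assumption \ref{ass} persists, $S$ remains a sphere, and $Z$ still has exactly two zeros on $S$, both elliptic. The key point is that \eqref{eq:cubic} holds for every distribution, by \eqref{eq:onS}. The return maps thus keep the form $t+ct^3+\O(t^4)$, with $c$ bounded away from zero and with a uniform remainder. Hence there are two discs of fixed size around the poles which no closed singular curve meets. Outside these discs we still have $Zz\neq0$. So no singular curve is closed.
\end{proof}

\subsection{Two closed singular curves}
We now take
\[
A=\tfrac13(r-2)^3+(z^2-1)(r-2)+\tfrac1{12}
\]
near the disc $\{(r-2)^2+z^2\le1\}$. On the boundary of this disc, $\partial_rA=0$ and $A=\frac1{12}-\frac23(r-2)^3$. This value is positive for $r\le2$, so the extension described above exists, with $A=r$ near the axis.

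The surface $S$ is the torus $\{(r-2)^2+z^2=1\}$. On it, $Z$ is proportional to
\[
(r-2)\,\partial_\vartheta+A\big(z\,\partial_r-(r-2)\,\partial_z\big).
\]
This field has no zero, so $D$ has step $3$ and there is no tangency point. The closed orbits are the two circles $S\cap\{r=\frac52\}$, on which $A=0$. They bound the annuli $U_\pm=S\cap\{\pm A>0\}$.

The set $\mathcal K=\{r>0,\ A\le0\}$ is compact. Let $\mathcal U$ be a rotation invariant open neighborhood of $\mathcal K$, relatively compact in the chart minus the axis. Choose $g$, $\mu$ and a smooth function $\chi\ge0$ with zero set $\mathcal K$, all three rotation invariant on $\mathcal U$. Let $g_t=(1+t\chi)^{-1}g$. Its sub-Laplacian $\Delta_t$ has the quadratic form
\[
\int(1+t\chi)|\nabla u|^2d\mu,
\]
where $\nabla$ and the norm refer to $g$. We denote its eigenvalues by $\lambda_j(t)$.

For a function $u$ on $\mathcal U$, let $u^\sharp$ be the sum of its Fourier modes $e^{in\vartheta}$ with $|n|>\hbar^{-4/3}$. These modes cannot cross the set $\{A=0\}$, on which $\partial_\vartheta$ is horizontal.

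\begin{lemma}\label{lem:barrier}
Fix $t\in[0,1]$ and $\psi\in C_c^\infty(\{A<0\})$. If $\Delta_tu=\lambda u$, with $\|u\|=1$ and $\lambda\le\hbar^{-2}$, then, uniformly in $u$,
\[
\mathrm{dist}\big(\lambda,\mathrm{spec}\,\Delta_0\big)\,\|\psi u^\sharp\|=\O(\hbar^\infty).
\]
\end{lemma}

\begin{proof}
Put $\varkappa=((\partial_rA)^2+\hbar^2)^{1/2}$ and $\mathfrak b=A/(\hbar\varkappa)$, and consider the layers $L_k=\mathcal U\cap\{|\mathfrak b|<k\}$. They are rotation invariant and, for small $\hbar$, relatively compact in $\mathcal U$.

We have $X_1A=\partial_rA$ and $X_2A=-A\,\partial_zA$. Hence the algebra generated by the smooth functions, $\hbar$, $\mathfrak b$, $\partial_rA/\varkappa$ and $\hbar/\varkappa$ is stable under $\hbar X_1$ and $\hbar X_2$. Cutoff functions of $\mathfrak b$ thus have bounded derivatives $\sX^I$ of all orders. By invariance, $u^\sharp$ solves the eigenvalue equation on $\mathcal U$. The energy inequality and \eqref{eq:RS}, applied with nested cutoffs, give
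\begin{equation}\label{eq:interior}
\big\||u^\sharp|_3\big\|_{L^2(L_k)}\le C_k\|u^\sharp\|_{L^2(L_{k+1})}.
\end{equation}

On $L_k$ we have $|A|\le k\hbar(|\partial_rA|+\hbar)$. Moreover $(\partial_rA)\partial_z=-[X_1,X_2]$, and $\partial_z$ is a smooth combination of brackets of length at most $3$. Therefore, on $L_k$,
\[
|\hbar\partial_\vartheta v|\le|\hbar X_2v|+k\,|\hbar^2(\partial_rA)\partial_zv|+k\,|\hbar^3\partial_zv|\le C_k|v|_3 .
\]
Parseval's identity and \eqref{eq:interior} now yield
\[
\hbar^{-1/3}\|u^\sharp\|_{L^2(L_k)}\le\|\hbar\partial_\vartheta u^\sharp\|_{L^2(L_k)}\le C_k\|u^\sharp\|_{L^2(L_{k+1})}.
\]
By iteration, both sides of \eqref{eq:interior} are $\O(\hbar^\infty)$.

Let $\chi_0$ be smooth, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[-\frac12,\infty)$. The function $v=\chi_0(\mathfrak b)u^\sharp$ is compactly supported in $\{A<0\}$, where $\Delta_t=\Delta_0$. Hence $\|(\Delta_0-\lambda)v\|=\O(\hbar^\infty)$. For small $\hbar$ we have $\psi v=\psi u^\sharp$, and the spectral theorem gives the result.
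\end{proof}

To exclude accidental resonances between the two sides, we use the eigenvalue variation method of Hassell \cite{Has}, much as Gomes \cite{Gom} does for mushroom billiards.

\begin{proof}[Proof of Theorem \ref{thm:split}]
Assertion (i) was checked above. By the min-max principle, each $\lambda_j$ is Lipschitz and nondecreasing in $t$, and $\lambda_j(t)\le C\lambda_j(0)$. By analytic perturbation theory, for $t$ outside a countable set,
\[
\lambda_j'(t)=\int\chi|\nabla u|^2d\mu
\]
for all $j$ and every normalized eigenfunction $u$ with eigenvalue $\lambda_j(t)$. Let
\[
\mathcal T_j=\big\{t:\lambda_j'(t)\ge1\ \text{ and }\ \mathrm{dist}(\lambda_j(t),\mathrm{spec}\,\Delta_0)\le j^{-3}\big\}.
\]
By \eqref{eq:count}, $\Delta_0$ has $\O(j)$ eigenvalues below $C\lambda_j(0)+1$. Changing variables and using monotonicity, we get
\[
|\mathcal T_j|\le\int_{\mathcal T_j}\lambda_j'\,dt\le Cj^{-2}.
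\]
By the Borel--Cantelli lemma, almost every $t$ lies in only finitely many $\mathcal T_j$. Fix such a $t$, outside the countable set above. Fix also an eigenbasis $(u_j)$ of $\Delta_t$ and a real $\psi\in C_c^\infty(\{A<0\})$ which is not identically zero on $U_-$.

Let $j$ be large, with $\lambda_j\le\hbar^{-2}$. There are two possibilities.
\begin{itemize}
\item If $\int\chi|\nabla u_j|^2d\mu<1$, we test the eigenvalue equation against $\chi u_j$ and find $\int\chi|u_j|^2d\mu\le C/\lambda_j$.
\item Otherwise, $\mathrm{dist}(\lambda_j,\mathrm{spec}\,\Delta_0)>j^{-3}\ge N_\hbar^{-3}$. Lemma \ref{lem:barrier} then gives $\|\psi u_j^\sharp\|=\O(\hbar^\infty)$.
\end{itemize}
On $\supp\psi$, the fields $X_1$, $X_2$ and $\partial_\vartheta$ span $TM$, and they commute with $u\mapsto u^\sharp$. So Lemma \ref{lem:HS} applies to $u\mapsto\psi(u-u^\sharp)$. Altogether,
\[
\Mean\Big[\min\Big(\int\chi|u_j|^2d\mu,\ \int\psi^2|u_j|^2d\mu\Big)\Big]\longrightarrow0 .
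\]

We pass to a subsequence of density one along which this minimum tends to zero and the conclusion of Corollary \ref{cor:torus}(ii) holds. Each quantum limit of this subsequence is a convex combination of $\nu_{U_+}$ and $\nu_{U_-}$ which annihilates $\chi$ or $\psi^2$. It is therefore $\nu_{U_-}$ or $\nu_{U_+}$, and the subsequence splits into two parts accordingly. By \eqref{eq:count}, applied to $\chi$ and to $\psi^2$, both parts have positive lower density.
\end{proof}

\appendix
\section{Subelliptic estimates}\label{app}

We state here three classical results on bracket generating structures on a closed manifold. We keep the notation of Section \ref{sec:conc}, and $d$ is the sub-Riemannian distance.

\begin{theorem}[Nagel--Stein--Wainger, \cite{NSW}]
Let $U_1,\dots,U_N$ be the iterated brackets of the fields $X_i$ up to a length at which they span $TM$, and let $n_a$ be the length of $U_a$. Uniformly for $q\in M$ and small $\hbar$,
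\begin{equation}\label{eq:NSW}
\mathcal V(q,\hbar)\asymp\sum_{a,b,c}|\det(U_a,U_b,U_c)(q)|\,\hbar^{n_a+n_b+n_c}.
\end{equation}
In particular, $\mathcal V(q,2\hbar)\le C\mathcal V(q,\hbar)$.
\end{theorem}

\begin{theorem}[Jerison--S\'anchez-Calle, \cite{JS}]
Let $p_t$ be the kernel of $e^{-t\Delta}$. For every $I$ there are $C,c>0$ such that, for $0<\hbar\le1$,
\begin{equation}\label{eq:heat}
|\sX^I_q\,p_{\hbar^2}(q,q')|\le\frac{C\,e^{-c\,d(q,q')^2/\hbar^2}}{\mathcal V(q,\hbar)},\qquad p_{\hbar^2}(q,q)\ge\frac c{\mathcal V(q,\hbar)}.
\end{equation}
\end{theorem}

\begin{theorem}[Rothschild--Stein, \cite{RS}]
For $n\ge0$, $0<\hbar\le1$ and $v\in C^\infty(M)$,
\begin{equation}\label{eq:RS}
\big\||v|_{n+2}\big\|\le C_n\Big(\big\||\hbar^2\Delta v|_n\big\|+\|v\|\Big).
\end{equation}
\end{theorem}

The last estimate is usually stated for $\hbar=1$. Multiplying it by $\hbar^{n+2}$ bounds the derivatives of order $n+2$. The lower orders follow from smaller values of $n$ and from $\|\hbar\nabla v\|^2=\langle\hbar^2\Delta v,v\rangle$.

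\end{document}
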